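\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The full van der Merwe formula]{The Full van der Merwe Formula and Asymptotic Periodicity for Semi-Coherent Interfaces}
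\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the minimal energy of a semi-coherent interface in the two-well Lauteri--Luckhaus model of Corica and Spadaro, where the defects form an arbitrary closed set. For a small misfit $\beta$ this energy was known up to a multiplicative constant. We show that it equals $E_0\beta(A_0-\log\beta)+O(\beta^{1+\sigma})$ per unit length, where $E_0$ is explicit and $A_0$ is determined by a problem for a single dislocation. The formula extends to every combination of misfit and misorientation, and so contains the Read--Shockley formula. We also prove that the dislocations of almost minimizers asymptotically form straight, equally spaced arrays with identical Burgers vectors.
\end{abstract}

\maketitle

\section{Introduction}

Two crystals whose lattice spacings differ by a small relative amount $\beta$ can be joined by inserting dislocations between them. Assuming that these are identical and equally spaced on a line, van der Merwe~\cite{vdM} obtained an energy per unit length which, for small $\beta$, takes the form
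\begin{equation}\label{e:classical}
E_0\,\beta\,(A_0-\log\beta).
\end{equation}
Here $E_0$ is an elastic constant and $A_0$ accounts for the cores. Read and Shockley~\cite{RS} found the same expression for tilt boundaries, with the misorientation in place of $\beta$.

In this paper we derive both terms of \eqref{e:classical}, and the periodic arrangement itself, by minimizing a nonlinear energy over all defect configurations. The two questions are related: moving the dislocations by a fraction of their spacing affects only the second term.

\subsection{Background and motivation}
The first derivation of the logarithmic scaling without an ansatz is due to Lauteri and Luckhaus~\cite{LL}, for tilt boundaries. Fortuna, Garroni and Spadaro~\cite{FGS} developed it into a $\Gamma$-convergence theorem, and Scardia and Tolotti~\cite{ST} gave upper bounds of the form \eqref{e:classical} for general Bravais lattices. The work closest to ours is that of Corica and Spadaro~\cite{CS}. They introduced the two-well model studied here and proved that, for small $\beta$, its minimal energy lies between two constant multiples of $\beta|\log\beta|$. The lower bounds of \cite{LL,FGS,CS} identify neither $E_0$ nor $A_0$.

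The optimality of equal spacing is known in Peierls--Nabarro type models \cite{FPS,DPS,DGP,CoSa}. There the elasticity is linear, the Burgers vectors are given, and the dislocations are confined to a given straight line. None of these restrictions is present below.

\subsection{The geometric two-well model}
We use the setting of~\cite{CS}, allowing also a rotation between the crystals. Fix $\tau,\lambda>0$; the parameter $\tau$ is called $\tau_0$ in~\cite{CS}. A configuration at scale $\eps$ consists of a closed set $S\subset\R^2$ and a field $A\in L^1_{\rm loc}(\R^2;\R^{2\times2})$ with $\spt(\curl A)\subset S$, such that
\begin{equation}\label{e:quant}
\oint_\ell A=0\qquad\text{or}\qquad\Big|\oint_\ell A\Big|\ge\tau\eps
\end{equation}
for every closed rectifiable curve $\ell$ in $\R^2\setminus S$. The circulation is that of any sufficiently fine mollification of $A$. Given $\mu\in(0,1]$, $\alpha\in\R$ and $\delta>0$, the class $\mathcal C_\eps(\mu,\alpha)$ consists of the configurations with
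\[
A=\mathrm{Id}\ \text{ on }\{x_2>\delta\},\qquad A=\mu R_\alpha\ \text{ on }\{x_2<-\delta\},
\]
where $R_\alpha$ is the rotation by $\alpha$. Let $K_\mu:=\SO(2)\cup\mu\SO(2)$ and write $B_r(V)$ for the $r$-neighborhood of a set $V$. For $L>\delta$ and $Q_L:=(-L,L)^2$ set
\begin{gather*}
\F_\eps(A,S;Q_L):=\int_{Q_L\setminus B_{\lambda\eps}(S)}\dist^2(A,K_\mu)\,dx+|B_{\lambda\eps}(S)\cap Q_L|,\\
E_L:=\liminf_{\eps\to0}\ \inf_{\mathcal C_\eps(\mu,\alpha)}\ \eps^{-1}\F_\eps(A,S;Q_L).
\end{gather*}

\subsection{Main results}
The misfit $\beta$, the total mismatch $m$ and the angle $\phi\in[0,\pi/2]$ are defined by
\[
\beta:=1-\mu,\qquad m:=|1-\mu e^{i\alpha}|,\qquad \cos\phi:=\beta/m .
\]
We always assume $m>0$, and we put
\[
\Theta(\phi):=\cos^2\phi\,(1+2\log\cos\phi)+\phi\sin2\phi,\qquad\Theta(\pi/2):=0 .
\]

\begin{theorem}\label{t:main}
There are an absolute exponent $\sigma>0$, a number $\Gamma=\Gamma(\lambda/\tau)$ and a constant $C=C(\tau,\lambda)$ such that, for all $\mu\in(0,1]$, $\alpha\in\R$ and $L>\delta>0$,
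\begin{equation}\label{e:main}
\Big|\frac{E_L}{2L}-\frac{\tau}{4\pi}\,m\,\big(|\log m|+\Gamma-\Theta(\phi)\big)\Big|\le C\,m^{1+\sigma}.
\end{equation}
Moreover, $C^{-1}Lm(1+|\log m|)\le E_L\le CLm(1+|\log m|)$ in the whole range of parameters.
\end{theorem}

In the case $\alpha=0$ of the main theorem of~\cite{CS} this gives
\[
E_L=\frac{\tau}{2\pi}\,L\,\beta\,\big(|\log\beta|+\Gamma-1+O(\beta^\sigma)\big).
\]
For $\mu=1$ it gives the Read--Shockley formula with $A_0=\Gamma$. Thus the constants $A_0$ of a tilt boundary and of a misfit interface differ by exactly $1$, whatever the core radius.

The expected spacing and Burgers vector, in units of $\eps$, are
\[
D:=\tau/m,\qquad b_*:=D\,(\mu R_\alpha-\mathrm{Id})e_1 .
\]
Since $S$ is arbitrary, we locate the dislocations by means of a square grid. Consider the squares $Q$ of a grid of side $s$ with $B_s(Q)\subset Q_L$. Such a square is \emph{marked} unless $\dist(\partial Q,S)\ge3\lambda\eps$ and $\oint_{\partial Q}A=0$. We write $z_Q$ for its center.

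\begin{theorem}\label{t:periodic}
For every $k\in\mathbb N$ and $\vartheta\in(0,\frac14)$ there is $\kappa=\kappa(k,\vartheta,\tau,\lambda)>0$ with the following property. Let $m<\kappa$, $\eps_j\to0$, and let $(A_j,S_j)\in\mathcal C_{\eps_j}(\mu,\alpha)$ satisfy
\[
\limsup_j\eps_j^{-1}\F_{\eps_j}(A_j,S_j;Q_L)\le E_L+\kappa Lm .
\]
Set $N_j:=2L/(\eps_jD)$. For $j$ large there is a grid of side at most $\vartheta\eps_jD$ such that:
\begin{enumerate}
\item[(i)] the number of marked squares differs from $N_j$ by at most $\vartheta N_j$;
\item[(ii)] for all but $\vartheta N_j$ marked squares $Q$, exactly $2k+1$ marked squares $Q^{-k},\dots,Q^k$ have their center in $B_{(k+1/2)\eps_jD}(z_Q)$. Their boundaries avoid $S_j$, and
\[
|z_{Q^l}-z_Q-l\eps_jDe_1|\le\vartheta\eps_jD,\qquad
\Big|\oint_{\partial Q^l}A_j-\eps_jb_*\Big|\le\vartheta\eps_j\qquad(|l|\le k).
\]
\end{enumerate}
\end{theorem}

The number $\Gamma$ is characterized variationally, by Proposition~\ref{p:core} and \eqref{e:H}, and we have no closed expression for it. The exponent $\sigma$ is not optimized. Theorem~\ref{t:periodic} is asymptotic as $m\to0$ and does not assert exact periodicity at fixed $m$.

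\subsection{Ideas of the proof}
In Section~\ref{s:reduction} we replace $A$ by a holomorphic function with the same circulations. Corica and Spadaro use a similar conformal replacement for their rigidity estimate \cite[Section~2]{CS}, and complex methods for energies of this kind go back to John~\cite{John}. What matters here is that the replacement loses no constant. We then concentrate the defects into simple poles by a randomly translated grid, a device familiar from Ginzburg--Landau theory~\cite{ABO}.

The energy is split according to the size of the strain. The part due to large strains is localized near the defects, and Section~\ref{s:core} computes its minimum for one dislocation. The constant that appears plays the role of the vortex core energy of~\cite{BBH}.

The part due to small strains contains the interactions and is treated in Section~\ref{s:hodograph}. For a meromorphic function $G$,
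\[
\int\Psi(G)\,dx=\int_\C\Psi(w)\sum_{G(z)=w}|G'(z)|^{-2}\,dw ,
\]
where $dw$ is the area measure. If $G$ is periodic, the number of terms per period is the number of poles. Moreover, by the residue theorem, $\sum_{G(z)=w}1/G'(z)$ depends only on the period and on the limits of $G$ as $x_2\to\pm\infty$; this is the mechanism behind Boole's identity~\cite{Boole}. The Cauchy--Schwarz inequality then shows that, for a given density of poles, the cotangent is optimal for every $\Psi\ge0$. We prove a version of this fact without periodicity.

Section~\ref{s:lower} combines the two bounds. Section~\ref{s:periodic} deduces Theorem~\ref{t:periodic} from near equality in the Cauchy--Schwarz inequality. The upper bound is proved in Appendix~\ref{a:upper}.

Unless stated otherwise, $C,c>0$ and the constants in $O(\cdot)$ depend only on $\tau$ and $\lambda$. The absolute exponent $\sigma>0$ may decrease from line to line.

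\section{Reduction to meromorphic fields}\label{s:reduction}

In this section and the next, lengths are measured in units of $\eps$.

\subsection{Holomorphic replacement}
Identify $\R^2$ with $\C$, and the matrix $A$ acting by $Av=fv+g\bar v$ with the form $f\,dz+g\,d\bar z$. Curl-free fields become closed forms, and circulations become periods. The wells become $K:=\{|w|\in\{1,\mu\}\}$ and the boundary values become $a^+:=1$ and $a^-:=\mu e^{i\alpha}$. With $d(w):=\dist(w,K)$ and $d_1(w):=\big||w|-1\big|$ we have
\begin{equation}\label{e:dist}
\dist^2(A,K_\mu)=2\,d(f)^2+2|g|^2,\qquad d\le d_1\le d+m .
\end{equation}
Let $\T g:=\frac1{\pi z}*g$ be the Cauchy transform, so that $\db\T g=g$. The Beurling transform $\partial\T$ is an isometry of $L^2(\C)$ and is of weak type $(1,1)$ \cite[Chapter~4]{AIM}. By the periods of a holomorphic function $F$ we mean those of $F\,dz$.

\begin{lemma}\label{l:holo}
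Let $A=f\,dz+g\,d\bar z$ be closed in an open set $U$, where $f,g\in L^2(U)$ vanish outside a bounded set. There is a holomorphic function $F$ on $U$ with the same periods as $A$ and $\|F-f\|_{L^2(U)}\le\|g\|_{L^2(U)}$. In particular,
\[
\int_Ud(F)^2\le\int_U\dist^2(A,K_\mu).
\]
\end{lemma}

\begin{proof}
Extend $g$ by zero and let $v:=\T g$. The form $A-dv=(f-\partial v)\,dz$ is closed and has the periods of $A$. Hence $F:=f-\partial v$ is holomorphic, and $\|\partial v\|_{L^2(\C)}=\|g\|_{L^2(U)}$. The last claim follows from $d(F)^2\le2d(f)^2+2|F-f|^2$ and \eqref{e:dist}.
\end{proof}

\begin{definition}
A \emph{holomorphic configuration} in an open set $\Omega$ consists of a closed set $S\subset\C$ and a function $F$, holomorphic in $U:=\{z\in\Omega:\dist(z,S)>\lambda\}$, whose nonzero periods have modulus at least $\tau$. Its energy above the level $t>0$ in $V\subset\Omega$ is
\[
J_t(F;V):=\int_{V\cap U}\big(d_1(F)^2-t^2\big)_++|V\setminus U|,\qquad J_t(F):=J_t(F;\Omega).
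\]
It is a \emph{core} if $\Omega=\C$, $S$ is compact, $F(\infty)=1$, the period $b(F)$ along large circles is nonzero, and all nonzero elements of the group generated by the periods have modulus at least $\tau$. We set
\[
\gamma(t):=\inf\{J_t(F):\ (F,S)\text{ is a core}\}.
\]
\end{definition}

Both $J_t$ and $\gamma(t)$ are nonincreasing in $t$, and $\gamma(t)\ge\pi\lambda^2$. For $x,x'\ge0$ and $\theta>0$, Young's inequality gives
\begin{equation}\label{e:young}
x'\le x+\theta t\quad\Longrightarrow\quad\big(x'^2-(1+\theta)^2t^2\big)_+\le(1+\theta)(x^2-t^2)_+ .
\end{equation}

\subsection{Approximation by simple poles}
Let $(F,S)$ be a holomorphic configuration with $J_1(F)<\infty$. Define
\[
\zeta:=\min\{1,(\lambda^{-1}\dist(\cdot,S)-2)_+\},\qquad \nu:=\db(\zeta F)=F\,\db\zeta .
\]
Suppose $B_{4\lambda}(\Omega')\subset\Omega$. A maximal $2\lambda$-separated subset of $S\cap\overline{B_{3\lambda}(\Omega')}$ has at most $J_1(F)/(\pi\lambda^2)$ points, and the balls of radius $5\lambda$ around them cover $\Omega'\cap\{\zeta\ne1\}$. Since $|F|\le2+(d_1(F)^2-1)_+$, it follows that
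\begin{equation}\label{e:mass}
|\Omega'\cap\{\zeta\neq1\}|+\|\nu\|_{L^1(\Omega')}\le CJ_1(F).
\end{equation}
For a square $Q$ put $b(Q):=2i\int_Q\nu$, and call $Q$ \emph{charged} if $b(Q)\ne0$. If $\dist(\partial Q,S)\ge3\lambda$, then $b(Q)=\oint_{\partial Q}F\,dz$.

\begin{lemma}\label{l:poles}
Let $\Omega'$ be the interior of a union of squares of a grid of side $s\ge1$, with $B_{4\lambda}(\Omega')\subset\Omega$. There is a meromorphic function $G$ on $\Omega'$ whose poles are the centers of the charged squares, are simple, and have residues $b(Q)/(2\pi i)$. It satisfies
\begin{equation}\label{e:weak}
|\{|G-\zeta F|>t\}|\le Cs\,J_1(F)/t\qquad(t>0),
\end{equation}
and, for $t\le1$ and every $1$-Lipschitz function $P:\C\to[0,t]$,
\begin{equation}\label{e:compare}
\|P(G)-\one_UP(F)\|^2_{L^2(\Omega')}\le Cst\,J_1(F).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu':=\nu\one_{\Omega'}-\sum_Q\frac{b(Q)}{2i}\delta_{z_Q}$ and $G:=\zeta F-\T\nu'$. Then $\db G=\sum_Q\frac{b(Q)}{2i}\delta_{z_Q}$ in $\Omega'$, which is the first claim.

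For a test function $\varphi$ we have $\langle\nu',\varphi\rangle=\sum_Q\int_Q\nu\,(\varphi-\varphi(z_Q))$. Writing each difference as an integral along a segment, we obtain $\nu'=\partial\nu_1+\db\nu_2$, with compactly supported measures $\nu_i$ of mass at most $CsJ_1(F)$. Thus $\T\nu'=\partial\T\nu_1+\nu_2$. The weak type estimate applies uniformly to the mollifications of this identity, and \eqref{e:weak} follows in the limit.

Integrating \eqref{e:weak} gives $\int\min\{|G-\zeta F|,t\}^2\le CstJ_1(F)$. Together with \eqref{e:mass}, this proves \eqref{e:compare}.
\end{proof}

\subsection{Regular squares}
Let $s$ be large and $r:=s^{0.99}$. A square $Q$ of side $s$ with $B_s(Q)\subset\Omega$ is \emph{regular} if
\[
J_{1/s}\big(F;B_{2r}(\partial Q)\big)<\pi\lambda^2 ,
\]
and \emph{irregular} otherwise. A regular square has $\dist(\partial Q,S)\ge2r-\lambda$. By Fubini's theorem, the average over all translations of a grid of side $s$ satisfies
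\begin{equation}\label{e:average}
\text{mean number of irregular squares}\le Cs^{-0.01}J_{1/s}(F).
\end{equation}

\begin{lemma}[Extraction of a core]\label{l:extract}
Let $Q$ be regular and charged, and let $t\ge s^{-0.96}$. There is a core $(\tilde F,S\cap Q)$ with $|b(\tilde F)|=|b(Q)|$ and
\[
J_{(1+\theta)t}(\tilde F)\le(1+\theta)J_t(F;Q),\qquad\theta:=Cs^{-0.01}.
\]
\end{lemma}

\begin{proof}
Let $z_0\in\partial Q$. The function $F$ is holomorphic in $B_r(z_0)$, and the mean of $d_1(F)^2$ there is at most $C/r^2$. As $(|F|-1)_+$ is subharmonic, $|F|\le1+C/r$ in $B_{r/2}(z_0)$. At some point of $B_{r/4}(z_0)$, the value of $F$ is within $C/r$ of a unit complex number $a_0$. Harnack's inequality and the gradient estimate for the nonnegative harmonic function $1+C/r-\re(\bar a_0F)$ give $|F'|\le C/r^2$ in $B_{r/4}(z_0)$. Hence there is $a$ with $|a|=1$ and
\[
|F-a|\le Cs/r^2\qquad\text{in }B_{r/4}(\partial Q).
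\]

Let $Q^+$ be the concentric square of side $s+r/4$ and put
\[
F_0(z):=\frac1{2\pi i}\oint_{\partial Q^+}\frac{F(y)-a}{y-z}\,dy .
\]
Then $|F_0|\le Cs^2/r^3=Cs^{-0.97}$ on $Q$. By Cauchy's formula, $\tilde F:=\bar a(F-F_0)$ extends holomorphically from $Q\cap U$ to the exterior of $Q$, with $\tilde F(\infty)=1$. By the maximum principle, $|\tilde F-1|\le\theta t$ outside $Q$. In $Q\cap U$ we have $d_1(\tilde F)\le d_1(F)+\theta t$. The energy bound now follows from \eqref{e:young}.

Each period of $\tilde F$ is $\bar a$ times a period of $F$. Redefine $\tilde F:=1$ on the bounded components of its domain, which does not increase the energy. The periods in the remaining component form a group, so $\tilde F$ is a core.
\end{proof}

\section{The core energy}\label{s:core}

Set $k_0:=\tau^2/(4\pi)$. This section proves the following expansion.

\begin{proposition}\label{p:core}
There is $\gamma_0\in\R$ such that, for small $t$,
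\[
\gamma(t)=k_0|\log t|+\gamma_0+O(t^\sigma).
\]
Moreover, there is a core with $|b(F)|=\tau$, $S\subset B_{t^{-2/3}}(0)$ and $J_t(F)\le\gamma(t)+Ct^\sigma$.
\end{proposition}

A dilation of the plane shows that $\gamma_0/k_0$ depends only on $\lambda/\tau$.

\subsection{Changing the level}
For a core with $J_1(F)<\infty$, Liouville's theorem gives $\zeta F=1+\T\nu$. Hence
\begin{equation}\label{e:decay}
|b(F)|\le CJ_1(F),\qquad|F(z)-1|\le\frac{CJ_1(F)}{\dist(z,S)}\quad\text{if }\dist(z,S)\ge4\lambda,
\end{equation}
and Lemma~\ref{l:poles} with $\Omega'=\C$ produces $G=1+\sum_Q\frac{b(Q)}{2\pi i(z-z_Q)}$.

Let $P_t:=\min\{d_1,t\}$. For $0<t<u\le\frac12$ we have $J_t(F)-J_u(F)=\int_U(P_u^2-P_t^2)(F)$. For a single pole,
\begin{equation}\label{e:onepole}
\int_\C(P_u^2-P_t^2)\Big(1+\frac b{2\pi iz}\Big)
=\frac{|b|^2}{4\pi^2}\int_\C\frac{(P_u^2-P_t^2)(w)}{|w-1|^4}\,dw
=\frac{|b|^2}{4\pi}\Big(\log\frac ut+O(u)\Big).
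\end{equation}
Indeed, the integral of $|w-1|^{-4}$ over the circle $|w|=\rho$ equals $2\pi\rho(1+\rho^2)|1-\rho^2|^{-3}$. This is $\frac\pi2|x|^{-3}(1+O(x))$ for $\rho=1+x$ and $|x|\le\frac12$, and
\[
\int_0^\infty(\min\{x,u\}^2-\min\{x,t\}^2)\,x^{-3}dx=\log(u/t).
\]
The other radii contribute $O(u^2)$. In particular, the core $F=1+\tau/(2\pi iz)$, $S=\{0\}$ gives a constant $C_0$ with
\begin{equation}\label{e:C0}
\tilde\gamma(t):=\gamma(t)-k_0|\log t|\le C_0\qquad(t\le\tfrac12).
\end{equation}

\begin{lemma}\label{l:dichotomy}
Let $t$ be small and let $F$ be a core with $J_t(F)\le2k_0|\log t|$. There is a grid of side $t^{-2/3}$ all of whose squares are regular. If at least two of them are charged, then $J_t(F)\ge1.9\,\gamma(t^{0.55})$. Otherwise exactly one is charged, and
\begin{equation}\label{e:transport}
J_t(F)=J_u(F)+\frac{|b(F)|^2}{4\pi}\log\frac ut+O(t^{1/25})\qquad\text{for }t^3\le u\le t^{3/4}.
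\end{equation}
\end{lemma}

\begin{proof}
The grid exists by \eqref{e:average}, and some square is charged because $b(F)\neq0$. If two are charged, apply Lemma~\ref{l:extract} to both at the level $t^{0.6}$ and use monotonicity.

If only $Q$ is charged, then $G=1+\frac{b(F)}{2\pi i(z-z_Q)}$. Let $V:=B_{t^{-4}}(S)$. Since $S$ is covered by $C|\log t|$ balls of radius $2\lambda$, we have $|V|\le t^{-9}$. By \eqref{e:decay}, both $d_1(F)$ and $d_1(G)$ are below $t^3$ outside $V$, so $P_u^2-P_t^2$ vanishes there for both functions. For $v\in\{t,u\}$ we have
\[
\|P_v(G)\|_{L^2(V)}^2\le C|\log t|^3,\qquad
\|P_v(G)-\one_UP_v(F)\|_{L^2(\C)}^2\le Ct^{1/12}|\log t|,
\]
by \eqref{e:decay} and \eqref{e:compare} respectively. So $J_t(F)-J_u(F)$ differs from $\int_\C(P_u^2-P_t^2)(G)$ by $O(t^{1/25})$, and \eqref{e:onepole} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{p:core}}\leavevmode

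\step{Step 1: the leading term.}
Let $\psi(t):=\gamma(t)/|\log t|$. Since $|b(F)|\ge\tau$, Lemma~\ref{l:dichotomy} gives
\[
\psi(t)\ge\min\Big\{1.04\,\psi(t^{0.55}),\ \tfrac34\psi(t^{3/4})+\tfrac14k_0-o(1)\Big\}\qquad(t\to0).
\]
Fix $t_1$ such that this holds for $t\le t_1$ with $o(1)\le k_0/8$. By induction on the intervals $[t_1^{(4/3)^l},t_1^{1/2}]$, the function $\psi$ is bounded below by the smaller of $k_0/2$ and $\inf_{[t_1,t_1^{1/2}]}\psi$, which is positive. Thus $\psi_0:=\liminf_{t\to0}\psi(t)$ belongs to $(0,k_0]$ and satisfies $\psi_0\ge\min\{1.04\,\psi_0,\frac34\psi_0+\frac14k_0\}$. Hence $\psi(t)\to k_0$.

\step{Step 2: existence of $\gamma_0$.}
By Step 1, if $t_0$ is small, $t\le t_0$ and $J_t(F)\le k_0|\log t|+C_0+2$, then the first alternative of Lemma~\ref{l:dichotomy} cannot occur. Suppose that
\begin{equation}\label{e:near}
J_t(F)\le k_0|\log t|+C_0+1,
\end{equation}
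and let $t\le u\le t_0$. Apply \eqref{e:transport} successively along the levels $\min\{t^{(3/4)^l},u\}$. The errors add up to at most $Cu^{1/25}$, which is below $1$ if $t_0$ is small. Since $|b(F)|\ge\tau$, the hypothesis with $C_0+2$ is therefore preserved at each stage. We obtain
\begin{equation}\label{e:descent}
J_t(F)=J_u(F)+\frac{|b(F)|^2}{4\pi}\log\frac ut+O(u^{1/25}),\qquad J_u(F)\le k_0|\log u|+C_0+2 .
\end{equation}
In particular, $\tilde\gamma(t)\ge\tilde\gamma(u)-Cu^{1/25}$. Together with \eqref{e:C0}, this shows that $\gamma_0:=\lim_{t\to0}\tilde\gamma(t)$ exists, is finite, and satisfies
\begin{equation}\label{e:half}
\tilde\gamma(u)\le\gamma_0+Cu^{1/25}.
\end{equation}
From now on $t_0$ is fixed.

\step{Step 3: shortening the Burgers vector.}
We claim that, for small $t$, a core satisfying \eqref{e:near} can be replaced by one with $|b|=\tau$ without increasing $J_t$. After a rotation of the variable, $b:=b(F)>0$. By \eqref{e:descent} with $u=t_0$,
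\[
J_1(F)\le C,\qquad \epsilon:=1-\tau/b\le C/|\log t|,
\]
and there is a grid of the fixed side $t_0^{-2/3}$ with all squares regular and exactly one charged. At most $C$ of its squares meet $S$.

The closed form $\varpi:=\im(F\,dz)$ has zero period along the boundary of each square. If $Q$ meets $S$, write $\varpi=d\psi_Q$ in $B_{r/4}(\partial Q)$, where $|\psi_Q|+|\nabla\psi_Q|\le C$ because $F$ is bounded there, as in the proof of Lemma~\ref{l:extract}. Let $\chi_Q$ be a cut-off supported in this collar and equal to $1$ near $\partial Q$. Define $\varpi':=\varpi-d(\chi_Q\psi_Q)$ on $Q\cap U$ for these squares, and $\varpi':=0$ elsewhere. Then $\varpi'$ is closed and $\|\varpi'\|_{L^2(U)}\le C$. The form $\varpi-\varpi'$ extends to a closed form on $\C$, so $\varpi'$ has the periods of $\varpi$.

Lemma~\ref{l:holo} applied to $4i\varpi'$ gives a holomorphic function $Y$ with $\|Y\|_{L^2(U)}\le C$, and hence $Y(\infty)=0$. Set
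\[
F_1:=(1-\epsilon)F+\epsilon+\epsilon Y .
\]
The group $\Lambda$ generated by the periods of $F$ is transformed by
\[
p=p_1+ip_2\ \longmapsto\ p'=(1-\epsilon)p_1+i(1+3\epsilon)p_2 .
\]
If $p\in\Lambda$ is real, then $p\in b\Z$ because $b<2\tau$, and so $p'\in\tau\Z$. If $p_2\ne0$, subtracting a multiple of $b$ shows that $p_2^2\ge\tau^2-b^2/4\ge\tau^2/2$. Then $|p'|^2\ge(1-\epsilon)^2\tau^2+8\epsilon p_2^2\ge\tau^2$. Thus $F_1$ is a core with $b(F_1)=\tau$.

For $w\neq0$, comparing squares gives
\[
0\le(1-\epsilon)|w|+\epsilon-|(1-\epsilon)w+\epsilon|\le\epsilon\,\Big|\frac w{|w|}-1\Big|^2\le4\epsilon\min\{1,|w-1|^2\}.
\]
Therefore $d_1(F_1)\le(1-\epsilon)d_1(F)+\epsilon Z$, where $Z:=4\min\{1,|F-1|^2\}+|Y|$. By \eqref{e:decay} and $J_1(F)\le C$ we have $\|Z\|_{L^2(U)}\le C$. The convexity of $x\mapsto(x^2-t^2)_+$ yields
\[
J_t(F_1)\le(1-\epsilon)J_t(F)+\epsilon\big(\|Z\|_{L^2(U)}^2+|\C\setminus U|\big)\le J_t(F)
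\]
for small $t$, because $J_t(F)\ge\gamma(t)\to\infty$.

\step{Step 4: conclusion.}
Let $t$ be small and $u:=t^{1/2}$. By Step 3 there is a core with $|b(F)|=\tau$ and $J_u(F)\le\gamma(u)+u$. Let $s:=t^{-2/3}=u^{-4/3}$. By \eqref{e:transport}, $J_{1/s}(F)\le C|\log t|$, so some grid of side $s$ has only regular squares. By Lemma~\ref{l:extract} at the level $u$ and Step 1, only one of them is charged. The core $\tilde F$ extracted from it has $|b(\tilde F)|=\tau$, and after a translation its defect set lies in $B_s(0)$. Applying \eqref{e:transport} to $\tilde F$, from the level $(1+\theta)u$ to the level $t$, we find
\[
\gamma(t)\le J_t(\tilde F)\le k_0|\log t|+\tilde\gamma(t^{1/2})+Ct^\sigma .
\]
Iteration along $t,t^2,t^4,\dots$ gives $\gamma_0\le\tilde\gamma(t)+Ct^\sigma$. With \eqref{e:half}, this proves the expansion and shows that $\tilde F$ is the required core. \qed

\section{The hodograph estimate}\label{s:hodograph}

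The field of the periodic array and the derivative of its inverse are
\[
G_*(z):=\frac{a^++a^-}2+i\,\frac{a^+-a^-}2\cot\frac{\pi z}D,\qquad
q(w):=\frac D{2\pi i}\Big(\frac1{w-a^+}-\frac1{w-a^-}\Big).
\]
The function $G_*$ has residues $b_*/(2\pi i)$, tends to $a^\pm$ as $x_2\to\pm\infty$, and satisfies $q(G_*)G_*'=1$. It maps the cylinder $\C/D\Z$ bijectively onto the Riemann sphere minus $\{a^+,a^-\}$. So the integral of $\Psi(G_*)$ over one period is $\int_\C\Psi|q|^2dw$. In Appendix~\ref{a:omega} we compute that, for $m\le t\le\frac14$,
\begin{equation}\label{e:omega}
\omega(t):=\int_\C\min\{d,t\}^2|q|^2\,dw=k_0\Big(\log\frac{2t}m+\frac12-\Theta(\phi)\Big)+O\Big(t+\frac mt\Big).
\end{equation}
The next theorem compares an arbitrary meromorphic field with $G_*$. It is stated in the original length units, and its proof may use constants that depend on all the data except $j$.

\begin{theorem}\label{t:hodo}
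Let $\eps_j\to0$ and $N_j:=2L/(\eps_jD)$. Let $\Omega_j\subset Q_L$ be open rectangles which eventually contain every compact subset of $Q_L$, and let $G_j$ be meromorphic in $\Omega_j$ with simple poles. Assume:
\begin{enumerate}
\item[(H0)] $\int_{\Omega_j}|G_j|^{1/2}$ and $\eps_j^{-1}\int_{\Omega_j}\min\{d(G_j),1\}^2$ are bounded;
\item[(H1)] $G_j\to a^\pm$ in measure on $Q_L\cap\{\pm x_2>\delta\}$;
\item[(H2)] $N_j^{-1}\sum_{G_j(z)=\infty}\delta_z$ converges vaguely in $Q_L$ to a measure $\varrho$ of finite mass $n$.
\end{enumerate}
Then $n>0$ and the following statements hold.
\begin{enumerate}
\item[(i)] For every Borel function $\Psi\ge0$,
\[
\liminf_j\frac1{\eps_j^2N_j}\int_{\Omega_j}\Psi(G_j)\ge\frac1n\int_\C\Psi|q|^2\,dw .
\]
\item[(ii)] For every compact $W\subset Q_L$ and every disc $\Sigma$ with $\overline\Sigma\cap K=\emptyset$,
\[
\limsup_j\frac1{2\eps_j^2N_j}\int_{W\cap\{G_j\in\Sigma\}}\!\!|1-\eps_jq(G_j)G_j'|^2
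\le\limsup_j\frac{|\{G_j\in\Sigma\}|}{\eps_j^2N_j}-(2-n)\int_\Sigma|q|^2 .
\]
\item[(iii)] Let $\varrho_{j,w}:=N_j^{-1}\sum_{G_j(z)=w}\delta_z$. For $\varphi\in C_c^\infty(Q_L)$, the functions $w\mapsto\int\varphi\,d\varrho_{j,w}$ converge to $\int\varphi\,d\varrho$ in $L^1_{\rm loc}(\C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may pass to subsequences, after first choosing one that realizes the limit on the left of (i) or (ii). By (H1), $G_j$ is nonconstant for large $j$. We discard the null set consisting of $K$ and of the critical values of all the $G_j$.

\step{Step 1: three identities.}
Put
\[
\xi_j:=\frac1{\eps_jq(G_j)G_j'},\qquad M_j(w):=\int|\xi_j|^2d\varrho_{j,w},\qquad
h_w(p):=\frac D{2\pi L\,q(w)\,(p-w)} .
\]
The area formula and the identities $\db\frac1z=\pi\delta_0$ and $\Delta\log|z|=2\pi\delta_0$ give
\begin{gather}
\frac1{\eps_j^2N_j}\int_{\Omega_j}\Psi(G_j)=\int_\C\Psi|q|^2M_j\,dw,\label{e:area}\\
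\db\,h_w(G_j)=\xi_j\varrho_{j,w},\label{e:residue}\\
\varrho_{j,w}-\varrho_{j,\infty}=(2\pi N_j)^{-1}\Delta\log|G_j-w| .\label{e:count}
\end{gather}
By Fubini's theorem, $w\mapsto\|(G_j-w)^{-1}\|_{L^1(\Omega_j)}$ is bounded in $L^1_{\rm loc}(\C)$. Since $|\log x|\le2x^{1/2}+x^{-1}$, hypothesis (H0) gives the same bound for $\|\log|G_j-w|\|_{L^1(\Omega_j)}$. So (iii) follows from \eqref{e:count} and $N_j\to\infty$. Likewise, $\varrho_{j,w}\to\varrho$ vaguely for every $w$ such that $h_w(G_j)$ is bounded in $L^1_{\rm loc}$.

\step{Step 2: compactness.}
By (H0), \eqref{e:area} and Fatou's lemma, there are a value $w$ and a subsequence along which $M_j(w)$ and $\|h_w(G_j)\|_{L^1}$ are bounded. By \eqref{e:residue} and the Cauchy--Schwarz inequality, the measures $\db h_w(G_j)$ are locally bounded. The operator $\T$ is compact from measures with a fixed compact support to $L^1_{\rm loc}$, so after multiplication by a cut-off we see that $h_w(G_j)$ is precompact in $L^1_{\rm loc}$. Thus, along a subsequence, $G_j\to a$ almost everywhere. Here $a$ takes values in $K$, and $a=a^\pm$ for $\pm x_2>\delta$.

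For each disc $B$, the map $p\mapsto(p-\cdot)^{-1}\in L^1(B)$ is bounded and continuous. By dominated convergence, along a further subsequence, $h_w(G_j)\to h_w(a)$ in $L^1_{\rm loc}(Q_L)$ for almost every $w$. Let $M(w):=\liminf_jM_j(w)$. By Fatou's lemma,
\begin{equation}\label{e:finite}
\int_\C\min\{d,1\}^2|q|^2M\,dw<\infty .
\end{equation}
By \eqref{e:residue}, the distribution $\nu_w:=\db h_w(a)$ satisfies $|\langle\nu_w,\varphi\rangle|^2\le M(w)\int|\varphi|^2d\varrho$. Hence, for almost every $w$,
\begin{equation}\label{e:density}
\nu_w=\psi_w\varrho\quad\text{with}\quad\int|\psi_w|^2d\varrho\le M(w),\qquad\text{and so}\quad|\nu_w|(Q_L)^2\le nM(w).
\end{equation}

\step{Step 3: the derivative of $a$ has only a jump part.}
If $\Phi\in C_c^\infty(\C)$ is holomorphic near $K$, then
\[
\Phi(a)=\frac1\pi\int_\C\frac{\db\Phi(w)}{a-w}\,dw .
\]
By \eqref{e:finite} and \eqref{e:density}, $\db[\Phi(a)]$ is a finite measure. Both $a$ and $\bar a$ are of the form $\Phi(a)$, because $\bar w=\rho^2/w$ on the circle $|w|=\rho$. Therefore $a\in BV(Q_L)$.

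Let $\tilde a$ be the approximate limit of $a$. By the chain rule \cite[Theorem~3.96]{AFP}, the diffuse part of $\db[\Phi(a)]$ is $\Phi'(\tilde a)$ times that of $\db a$. So \eqref{e:density} shows that the diffuse part of $\db a$ has the form $\psi\varrho$, where
\[
\int\frac{|\psi|^2}{|\tilde a-w|^4}\,d\varrho\le C|q(w)|^2M(w)\qquad\text{for almost every }w .
\]
Multiply by $\min\{d(w),1\}^2$ and integrate in $w$. The right-hand side stays finite by \eqref{e:finite}. On the other hand,
\[
\int_\C\frac{\min\{d(w),1\}^2}{|p-w|^4}\,dw=\infty\qquad\text{for every }p\in K .
\]
Hence $\psi=0$. By the chain rule, the diffuse part of $\db\bar a$ vanishes too. Thus $Da$ is concentrated on the jump set.

\step{Step 4: conclusion.}
Let $\mathbf n\in\C$ be the unit normal to the jump set and $[h_w(a)]$ the jump. The measures $\db h_w(a)$ and $\partial h_w(a)$ have densities $\frac12[h_w(a)]\mathbf n$ and $\frac12[h_w(a)]\bar{\mathbf n}$ with respect to length, so they have the same total variation. Since $\db-\partial=i\partial_2$, vertical slicing and the definition of $q$ give
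\[
\nu_w(Q_L)-\partial h_w(a)(Q_L)=2iL\big(h_w(a^+)-h_w(a^-)\big)=2 .
\]
Consequently,
\begin{equation}\label{e:trace}
|\nu_w|(Q_L)+\re\nu_w(Q_L)\ge2 .
\end{equation}
In particular $|\nu_w|(Q_L)\ge1$, and \eqref{e:density} gives $nM(w)\ge1$. Now (i) follows from \eqref{e:area} and Fatou's lemma.

For (ii), take $\varphi\in C_c^\infty(Q_L;[0,1])$ equal to $1$ on $W$. We use the area formula and the inequality
\[
\tfrac12|\xi-1|^2\le\tfrac12|\xi-1|^2+\tfrac12(|\xi|-1)^2=|\xi|^2+1-(|\xi|+\re\xi).
\]
The $j$-th term on the left of (ii) is then at most
\[
\int_\Sigma|q|^2\Big(M_j+\int\varphi\,d\varrho_{j,w}-\int\varphi\,(|\xi_j|+\re\xi_j)\,d\varrho_{j,w}\Big)dw .
\]
The first two contributions are controlled by \eqref{e:area} and (iii). The last inner integral is nonnegative and, by \eqref{e:residue}, its lower limit is at least $\int\varphi\,d(|\nu_w|+\re\nu_w)$. Apply Fatou's lemma, let $\varphi\uparrow1$ and use \eqref{e:trace}.
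\end{proof}

\section{Energy lower bound}\label{s:lower}

For small $m$ we split the energy at the level where the two parts cost the same. Define $\eta$ and $H$ by
\[
H:=k_0|\log\eta|+\gamma_0=k_0\Big(\log\frac{2\eta}m+\frac12-\Theta(\phi)\Big).
\]
Then $\eta\asymp m^{1/2}$ and
\begin{equation}\label{e:H}
2H=k_0\big(|\log m|+\Gamma-\Theta(\phi)\big),\qquad\Gamma:=\frac{\gamma_0}{k_0}+\log2+\frac12 .
\end{equation}
Thus \eqref{e:main} says that the energy per period, $DE_L/(2L)$, equals $2H+O(m^\sigma)$.

\subsection{Proof of Theorem~\ref{t:main}}
For small $m$, the upper bound in \eqref{e:main} is Lemma~\ref{l:upper}. For the lower bound, let $(A_j,S_j)\in\mathcal C_{\eps_j}(\mu,\alpha)$ with $\eps_j\to0$, and set
\[
\E_j:=\eps_j^{-2}\F_{\eps_j}(A_j,S_j;Q_L),\qquad N_j:=\frac{2L}{\eps_jD},\qquad\bar\E:=\lim_j\frac{\E_j}{N_j}.
\]
We pass to subsequences so that all the limits below exist. We measure lengths in units of $\eps_j$, except when applying Theorem~\ref{t:hodo}. The level set $\{\dist(\cdot,S)=\lambda\}$ is Lebesgue negligible. So Lemma~\ref{l:holo} gives holomorphic configurations $F=F_j$ in $\Omega=Q_{L/\eps_j}$ with
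\begin{equation}\label{e:start}
\int_Ud(F)^2+|\Omega\setminus U|\le\E_j,\qquad\text{and hence}\quad J_1(F)\le\E_j .
\end{equation}
In Steps 1--4 we assume that $m$ is small and, as we may, that $\bar\E\le2H+1$.

\step{Step 1: two nested grids.}
Let
\[
M:=\lceil m^{-1/40}\rceil,\qquad s_1:=\frac1{M\eta},\qquad s_2:=\frac M\eta,\qquad
\eta_1:=\eta,\qquad\eta_2:=\frac\eta{M^2},\qquad h:=2k_0\log M .
\]
Then $3h\le H$, $s_i\eta_i=1/M$, $s_1^{-0.96}\le M^2\eta$ and $s_2^{-0.96}\le\eta$. By Proposition~\ref{p:core} and \eqref{e:omega}, up to errors $O(m^\sigma)$,
\begin{equation}\label{e:values}
\gamma(\eta)=\omega(\eta)=H,\qquad\gamma(M^2\eta)=\omega(\eta_2)=H-h .
\end{equation}
Since $m\le1/(2s_i)$, \eqref{e:young} gives $J_{1/s_i}(F)\le2\E_j$.

Take a grid of side $s_2$, keep the squares with $B_{s_2}(Q)\subset\Omega$, and let $\Omega'$ be the interior of their union. Subdivide these \emph{coarse} squares into \emph{fine} squares of side $s_1$. By \eqref{e:average}, the grid can be placed so that at most $Cm^\sigma N_j$ squares of either size are irregular. Let $n_1$ and $n_2$ be the limits of the numbers of charged fine and coarse squares divided by $N_j$. Since $b(\cdot)$ is additive, $n_2\le n_1$.

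\step{Step 2: large strains.}
By \eqref{e:start} and \eqref{e:young} with $\theta=m/\eta$,
\begin{equation}\label{e:split}
\E_j\ge\int_U\min\{d(F),\eta\}^2+(1+m/\eta)^{-1}J_{\eta+m}(F).
\end{equation}
For a coarse square $Q$, let $k(Q)$ be the number of its regular charged fine squares. Let $\iota(Q)=1$ if $Q$ is charged and $\iota(Q)=0$ otherwise. Lemma~\ref{l:extract}, applied to the fine squares at the level $M^2\eta$, gives
\begin{equation}\label{e:fine}
J_{\eta+m}(F;Q)\ge k(Q)\,(H-h-Cm^\sigma).
\end{equation}
In particular, $n_1\le C$. If $Q$ and all its fine squares are regular, we claim that
\begin{equation}\label{e:coarse}
J_{\eta+m}(F;Q)\ge k(Q)\,(H-Cm^\sigma)-2h\,\big(k(Q)-\iota(Q)\big).
\end{equation}
If $k(Q)=0$, then $\iota(Q)=0$ and there is nothing to prove. If $k(Q)=1$, then $\iota(Q)=1$ and we apply Lemma~\ref{l:extract} to $Q$ itself. If $k(Q)\ge2$, then $k(Q)\le2(k(Q)-\iota(Q))$ and we use \eqref{e:fine}.

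For the remaining coarse squares, of which there are at most $Cm^\sigma N_j$, \eqref{e:fine} gives \eqref{e:coarse} up to a loss of $2h$. Summing over $Q$ we obtain
\begin{equation}\label{e:inner}
\lim_jN_j^{-1}J_{\eta+m}(F)\ge n_1H-2h(n_1-n_2)-Cm^\sigma .
\end{equation}

\step{Step 3: small strains.}
Let $G^1_j$ and $G^2_j$ be given by Lemma~\ref{l:poles} for the fine and the coarse grid. After returning to the original length units, they satisfy the hypotheses of Theorem~\ref{t:hodo}. Indeed, areas are multiplied by $\eps_j^2$, and $\eps_j^2\E_j$ is of order $\eps_j$. So (H0) follows from \eqref{e:start}, \eqref{e:weak} and \eqref{e:compare}. Hypothesis (H1) follows from Lemma~\ref{l:holo}, \eqref{e:mass} and \eqref{e:weak}. Finally, (H2) holds along a subsequence, with mass at most $n_i$.

For $t\in\{\eta_1,\eta_2\}$ define
\[
I(t):=\lim_j\frac1{N_j}\int_{U\cap\Omega'}\min\{d(F),t\}^2,\qquad
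I_i(t):=\lim_j\frac1{N_j}\int_{\Omega'}\min\{d(G^i_j),t\}^2 .
\]
We have $I(t)\le C|\log m|$. By \eqref{e:compare}, it follows that $|I(t)-I_i(t)|\le Cm^\sigma$ when $t\le\eta_i$. Hence
\[
I(\eta)\ge\big(I_1(\eta)-I_1(\eta_2)\big)+I_2(\eta_2)-Cm^\sigma .
\]
Apply Theorem~\ref{t:hodo}(i) to $G^1_j$ with $\Psi=\min\{d,\eta\}^2-\min\{d,\eta_2\}^2$, and to $G^2_j$ with $\Psi=\min\{d,\eta_2\}^2$. Since $1/x\ge2-x$ for $x>0$,
\[
I_1(\eta)-I_1(\eta_2)\ge(2-n_1)\big(\omega(\eta)-\omega(\eta_2)\big),\qquad
X:=I_2(\eta_2)-(2-n_2)\,\omega(\eta_2)\ge0 .
\]
By \eqref{e:values},
\begin{equation}\label{e:outer}
I(\eta)\ge(2-n_1)h+(2-n_2)(H-h)+X-Cm^\sigma .
\end{equation}

\step{Step 4: conclusion for small $m$.}
Inserting \eqref{e:inner} and \eqref{e:outer} in \eqref{e:split}, we find
\begin{equation}\label{e:final}
\bar\E\ge2H+(H-3h)(n_1-n_2)+X-Cm^\sigma\ge2H+X-Cm^\sigma .
\end{equation}
This proves \eqref{e:main} for $m\le m_0$, with $m_0=m_0(\tau,\lambda)$.

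\step{Step 5: the remaining range.}
For any $m$, the choice $S=\{x_2=0\}$ and $A=a^\pm$ on $\{\pm x_2>0\}$ gives $E_L\le4\lambda L$. So \eqref{e:main} holds for $m\ge m_0$ after enlarging $C$.

Finally, take a sequence realizing $E_L$ and apply Lemma~\ref{l:poles} with $s=1$. By the covering that precedes \eqref{e:mass}, there are at most $C\E_j$ charged squares. By \eqref{e:compare}, $\int\min\{d(G_j),1\}^2\le C\E_j$. Theorem~\ref{t:hodo}(i) now gives
\[
C\bar\E^2\ge\omega(1)\ge\int_{3<|w|<4}|q|^2\,dw\ge c .
\]
Thus $E_L\ge cLm$ for all $m$. Together with \eqref{e:main}, this proves the last assertion. \qed

\section{Asymptotic periodicity}\label{s:periodic}

We measure lengths in units of the spacing and values in units of $m$. For a unit complex number $\hat b$, the rescaled versions of $G_*-1$ and $q$ are
\[
u_{\hat b}(y):=\frac{\hat b}2(1-i\cot\pi y),\qquad
\hat q(w):=\frac1{2\pi i}\Big(\frac1w-\frac1{w-\hat b}\Big).
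\]
For a meromorphic function $u$, set
\[
\mathfrak d(u):=\one_{\{u\in B_1(3)\}}\,|1-\hat q(u)u'|^2 .
\]
On $B_1(3)$, $|\hat q|$ is bounded above and below by positive absolute constants.

\begin{lemma}\label{l:local}
For every $k\in\mathbb N$ and $\vartheta\in(0,\frac14)$ there is $\epsilon>0$ with the following property. Let $|\hat b|=1$, and let $u$ be meromorphic in $B_{k+2}(0)$ with $u(0)\in B_{1/2}(3)$ and $\int_{B_{k+2}(0)}\mathfrak d(u)\le\epsilon$. Let $y_0:=-\frac1{2\pi i}\log(1-\hat b/u(0))$, with the principal branch. Then:
\begin{enumerate}
\item[(a)] $u$ has exactly $2k+1$ poles in $B_{k+3/4}(y_0)$, one in each disc $B_{\vartheta/2}(y_0+l)$ with $|l|\le k$, and their residues satisfy $|2\pi i\operatorname{res}-\hat b|\le\vartheta/\tau$;
\item[(b)] $u\neq u(0)$ in $B_{1/2}(0)\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $u_{\hat b}(y_0)=u(0)$ and $|y_0|<1/10$. Suppose that $u_i$ are counterexamples with $\epsilon_i\to0$. We may assume that $\hat b_i$ and $u_i(0)$ converge.

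We first show that $(u_i)$ is normal. Otherwise, Zalcman's lemma~\cite{Z} provides, along a subsequence, points $y_i$ converging inside the disc and radii $r_i\to0$ such that $u_i(y_i+r_i\,\cdot)$ converges locally uniformly, in the spherical metric, to a nonconstant meromorphic function on $\C$. Its range is dense, so it meets $B_1(3)$. Hence there are discs of vanishing area on which $u_i\in B_1(3)$ and on which $\int|u_i'|^2$ is bounded away from zero. This contradicts $\epsilon_i\to0$.

A subsequence therefore converges locally uniformly to a meromorphic function $u$. Near $0$ it solves $\hat q(u)u'=1$. By uniqueness for this equation and analytic continuation, $u=u_{\hat b}(y_0+\cdot)$. Hurwitz's theorem and the residue formula now give (a) and (b) for large $i$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:periodic}}
It suffices to obtain the conclusion along a subsequence of any given subsequence. We use the coarse grid of Section~\ref{s:lower}, whose side $s_2\eps_j$ is below $\vartheta\eps_jD$ for small $m$, and we write $G_j:=G_j^2$. By Theorem~\ref{t:main}, $\bar\E\le2H+C\kappa^\sigma$. So \eqref{e:final} gives $X\le C\kappa^\sigma$.

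\step{Step 1: the number of dislocations.}
Let $n\le n_2$ be the mass in (H2), and put
\[
\Sigma:=B_m(1+3m),\qquad v:=m^2\int_\Sigma|q|^2\le C,\qquad V:=\lim_j\frac{m^2|\{G_j\in\Sigma\}|}{\eps_j^2N_j}.
\]
Theorem~\ref{t:hodo}(i) applies to the nonnegative functions $m^2\one_\Sigma$ and $\min\{d,\eta_2\}^2-m^2\one_\Sigma$. It gives $V\ge v/n$ and $I_2(\eta_2)\ge V+(\omega(\eta_2)-v)/n$. Hence
\[
X\ge\Big(V-\frac vn\Big)+\omega(\eta_2)\Big(\frac{(n-1)^2}n+(n_2-n)\Big).
\]
All terms on the right are nonnegative, and $\omega(\eta_2)\ge1$ for small $m$. Therefore
\begin{equation}\label{e:small}
|n-1|+|n_2-1|\le C\kappa^\sigma,\qquad V-(2-n)v\le C\kappa^\sigma .
\end{equation}
Every charged square is marked, and every marked square is charged or irregular. This proves (i).

\step{Step 2: the local pattern.}
Choose $\varphi\in C_c^\infty(Q_L;[0,1])$ with $\int\varphi\,d\varrho\ge n-\kappa$, and a compact neighborhood $W\subset Q_L$ of $\spt\varphi$. Set $\hat b:=b_*/\tau$ and
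\[
u_j(y):=\frac{G_j(\eps_jDy)-1}m,\qquad W_j:=\frac W{\eps_jD},\qquad W_j':=\frac{\spt\varphi}{\eps_jD}.
\]
By Theorem~\ref{t:hodo}(ii) and \eqref{e:small}, $\int_{W_j}\mathfrak d(u_j)\le C\kappa^\sigma N_j$ for large $j$.

Let $\epsilon$ be given by Lemma~\ref{l:local}, and let $C'$ denote constants that may also depend on $k$ and $\vartheta$. By Fubini's theorem, the set
\[
Z_j:=\Big\{y\in W_j':\int_{B_{k+2}(y)}\mathfrak d(u_j)>\epsilon\Big\}
\]
has area at most $C'\kappa^\sigma N_j$. The area formula gives
\[
\int_{B_1(3)}\#\{y\in Z_j:u_j(y)=w\}\,dw\le C\int_{Z_j}\big(1+\mathfrak d(u_j)\big)\le C'\kappa^\sigma N_j .
\]
By Theorem~\ref{t:hodo}(iii), some $w_j\in B_{1/2}(3)$ therefore has at least $(1-C'\kappa^\sigma)N_j$ preimages in $W_j'\setminus Z_j$.

Apply Lemma~\ref{l:local} around each of these preimages, and assign to it the pole with $l=0$. The shift $y_0$ is the same for all of them, so by (b) the assignment is injective. By (a), the assigned poles are at mutual distance at least $\frac12$. Discard those within distance $k+1$ of the center of an irregular square. This removes at most $C'm^\sigma N_j$ poles.

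Near each remaining pole, the marked squares are regular and correspond exactly to the poles of $u_j$. The circulation of $A_j$ around such a square is $2\pi i\tau\eps_j$ times the residue of $u_j$. Hence (a) gives the pattern in (ii) for at least $(1-C'\kappa^\sigma)N_j$ marked squares. In view of Step 1, the theorem follows for $\kappa$ small. \qed

\appendix

\section{The energy of the periodic array}\label{a:omega}

We prove \eqref{e:omega}. We have $|q|^2=\frac{\tau^2}{4\pi^2}|w-a^+|^{-2}|w-a^-|^{-2}$. For $|w|=\rho$, let $r_\pm:=\min\{\rho/|a^\pm|,|a^\pm|/\rho\}$ and $r:=r_+r_-$. Each factor $|w-a^\pm|^{-2}$ is a Poisson kernel of parameter $r_\pm$ divided by $|\rho^2-|a^\pm|^2|$. The convolution rule for Poisson kernels gives
\[
\int_0^{2\pi}\frac{\rho\,d\theta}{|\rho e^{i\theta}-a^+|^2|\rho e^{i\theta}-a^-|^2}
=\frac{2\pi\rho}{|\rho^2-1||\rho^2-\mu^2|}\cdot\frac{1-r^2}{(1-r)^2+4r\sin^2(\alpha/2)} .
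\]
The radii with $|\rho-1|>\frac12$ contribute $O(t^2)$ to $\omega(t)$. For the others, write $p:=|\rho-1|$ and $p':=|\rho-\mu|$. Since $m^2=\beta^2+4\mu\sin^2(\alpha/2)$, the last expression equals
\[
\frac{\pi(p+p')}{pp'\,\big((p+p')^2+m^2-\beta^2\big)}\,\big(1+O(p+p')\big).
\]
As $d=\min\{p,p'\}$, the error term contributes at most $C\int\min\{1,t^2/d^2\}\,d\rho\le Ct$.

In the main term we extend the integration to all $\rho\in\R$, at a cost $O(t^2)$, and substitute $\rho=\frac12(1+\mu+mx)$. With $c:=\cos\phi$, $s:=\sin\phi$ and $T:=2t/m$, symmetry in $x$ gives
\[
\frac{\omega(t)}{k_0}=\int_0^cc\,\frac{c-x}{c+x}\,dx+\int_c^\infty\frac{x\min\{x-c,T\}^2}{(x^2-c^2)(x^2+s^2)}\,dx+O(t).
\]
The first integral is $c^2(2\log2-1)$. In the second, the range $x>T+c$ gives $\frac12+O(1/T)$. On $(c,T+c)$ the integrand is
\[
\frac{2c^2}{x+c}+\frac{(1-2c^2)x-2cs^2}{x^2+s^2},
\]
and its integral is $\log T-2c^2\log(2c)-2cs\phi+O(1/T)$. The sum of the three terms is $\log T+\frac12-\Theta(\phi)+O(1/T)$, as claimed.

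\section{The upper bound construction}\label{a:upper}

\begin{lemma}\label{l:upper}
For small $m$, with $H$ as in \eqref{e:H},
\[
\limsup_{\eps\to0}\ \inf_{\mathcal C_\eps(\mu,\alpha)}\eps^{-1}\F_\eps(A,S;Q_L)\le\frac{2L}D\,(2H+Cm^\sigma).
\]
\end{lemma}

\begin{proof}
We construct a $D$-periodic configuration at scale $\eps=1$ that equals $a^\pm$ for large $\pm x_2$ and has energy at most $2H+Cm^\sigma$ in $\Pi:=\{|x_1|\le D/2\}$. Its rescalings belong to $\mathcal C_\eps(\mu,\alpha)$ for small $\eps$, and $Q_L$ meets at most $2L/(\eps D)+2$ periods. The lemma then follows.

\step{Step 1: a periodic holomorphic field.}
Let $(F,S)$ be the core of Proposition~\ref{p:core} for $t=\eta$, with the variable rotated so that $b(F)=b_*$. Then $S\subset B_\rho(0)$, where $\rho:=\eta^{-2/3}\ll D$. From $\zeta F=1+\T\nu$ and \eqref{e:mass} we get
\[
R(z):=F(z)-1-\frac{b_*}{2\pi iz}=O\Big(\frac{\rho|\log m|}{|z|^2}\Big)\qquad(|z|\ge3\rho).
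\]
Set $F_\#:=G_*+\sum_{l\in\Z}R(\cdot-lD)$. The function $F_\#-F$ extends holomorphically to all of $\Pi$. It is bounded there by $Cm$, because $\cot z-1/z$ is bounded on $\{|\re z|\le\pi/2\}$. By \eqref{e:young} and $d\le d_1$, with $\eta':=\eta+Cm$,
\[
\int_{\Pi\cap U}\big(d(F_\#)^2-\eta'^2\big)_++|\Pi\setminus U|\le(1+Cm/\eta)J_\eta(F)\le H+Cm^\sigma .
\]
On $\Pi\setminus B_{3\rho}(0)$ we have
\[
|F_\#-G_*|\le C\rho|\log m|\Big(\frac1{|z|^2}+\frac1{D(D+|x_2|)}\Big).
\]
Hence $\int_{\Pi\cap U}\min\{|F_\#-G_*|,\eta'\}^2\le C\eta^{1/3}|\log m|$. It follows that $\int_{\Pi\cap U}\min\{d(F_\#),\eta'\}^2\le\omega(\eta')+Cm^\sigma$. Adding the two parts,
\begin{equation}\label{e:holoupper}
\int_{\Pi\cap U}d(F_\#)^2+|\Pi\setminus U|\le2H+Cm^\sigma .
\end{equation}

\step{Step 2: the elastic field.}
Let $p$ be a measurable nearest point to $F_\#$ in $K$. Regard $g:=\frac12(p-F_\#)\one_{\Pi\cap U}$ as an $L^2$ function on the cylinder $\C/D\Z$. The cylinder carries no nonzero holomorphic $L^2$ function, so the functions $\partial v$ with $v\in C_c^\infty(\C/D\Z)$ are dense in $L^2$. They also satisfy $\|\db v\|_2=\|\partial v\|_2$. For $A:=F_\#dz+dv$, \eqref{e:dist} gives
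\[
\int_{\Pi\cap U}\dist^2(A,K_\mu)\le2\|\partial v-2g\|_2^2+2\|\partial v\|_2^2 .
\]
As $\partial v\to g$, the right-hand side tends to $4\|g\|_2^2=\int_{\Pi\cap U}d(F_\#)^2$.

For large $\pm x_2$, the function $F_\#-a^\pm$ is holomorphic, periodic and tends to zero. It therefore has a periodic primitive that decays exponentially. Cutting off this primitive far away makes $A=a^\pm$ for large $\pm x_2$, at an arbitrarily small cost.

\step{Step 3: filling the holes.}
The set $\C\setminus U$ has finitely many components, and each contains a point $z_i\in S$. Let $b_i$ be the integral of $F\,dz$ along a cycle in $U$ winding once around the $i$-th component and not around the others. Then $b_i$ lies in the group $\Lambda$ generated by the periods of $F$, and
\[
F\,dz=\sum_i\frac{b_i\,dz}{2\pi i(z-z_i)}+d\Phi
\]
with $\Phi$ holomorphic in $U$.

Given $\epsilon>0$, replace $\Phi$ by $\chi\Phi$, where $\chi$ is smooth, vanishes near $\C\setminus U$, and equals $1$ outside $B_{\lambda+\epsilon}(S)$. Doing this in each period, we obtain a locally integrable field on $\C$ whose curl is supported at the points $z_i+D\Z$ and whose circulations lie in $\Lambda$. With the defect set $\overline{B_\epsilon(S)}+D\Z$, it satisfies \eqref{e:quant} and agrees with $A$ wherever the elastic energy is counted. The core area per period tends to $|\Pi\setminus U|$ as $\epsilon\to0$. The claim now follows from \eqref{e:holoupper}.
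\end{proof}

\end{document}
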